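\documentclass[twoside,11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newenvironment{proof}[1][Proof]{\noindent\textbf{#1:} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Hilbert metrics and quasi-flats}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The quasi-flats of top dimension in an arbitrary Hilbert geometry $(D,h_D)$ are classified. Each of them stays uniformly close to the convex hull of boundedly many extreme points of $\overline D$. Up to finite Hausdorff distance they correspond bijectively to spheres made of flags of faces of $\overline D$, and those of small distortion are simplices. We also determine the normed spaces whose large balls embed into $(D,h_D)$ with a given distortion. In particular, no Hilbert geometry contains a Euclidean plane. No symmetry or regularity of $D$ is assumed.
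\end{abstract}

\section{Introduction}

Minkowski's norms and Hilbert's metrics are the two classical ways to obtain from a convex body a metric for which straight lines are geodesics, and Busemann develops them side by side in \cite{bus}. It is known when the two constructions give the same space. This paper is about the finer question of which Minkowski spaces occur \emph{inside} a given Hilbert geometry, exactly or with bounded distortion, and where they lie.

Let $D\subset\R^n$ be a bounded open convex set. If the line through two distinct points $x,y\in D$ meets $\partial D$ in $\bar x$ and $\bar y$, in the order $\bar x,x,y,\bar y$, then the Hilbert distance of $x$ and $y$ is
$$
h_D(x,y)=\log\frac{|y-\bar x|\,|x-\bar y|}{|x-\bar x|\,|y-\bar y|}.
$$
For an open $k$-simplex this metric space is isometric to
$$
V_k:=\R^{k+1}/\R(1,\dots,1),\qquad \|t\|=\max_i t_i-\min_i t_i ,
$$
see \cite{dlh} and \cite{nuss}. All normed spaces below are real and finite dimensional. A map $\varphi$ between metric spaces is an \emph{$(L,A)$-embedding} if
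$$
L^{-1}d(z,w)-A\le d(\varphi(z),\varphi(w))\le L\,d(z,w)+A
$$
for all $z,w$. The image of such an embedding of a $k$-dimensional normed space is a \emph{$k$-dimensional quasi-flat}.

Our starting point is the following result. The ``only if'' part of (i) is due to Foertsch and Karlsson \cite{fk}, and (ii) is due to Bernig \cite{ber}, Vernicos \cite{ver}, and Colbois and Verovic \cite{cv}.

\begin{theorem}\label{theo-known}
\begin{description}
\item[(i)] $(D,h_D)$ is isometric to a normed space precisely when $\overline D$ is a simplex.
\item[(ii)] $(D,h_D)$ is quasi-isometric to a normed space precisely when $\overline D$ is a polytope.
\end{description}
\end{theorem}

A \emph{limit} of $D$ is a bounded convex domain which is a Hausdorff limit of bounded projective images of $D$. A simplex is \emph{properly embedded} in a domain if its relative interior lies in the domain and its relative boundary lies in the boundary of the domain. The \emph{rank} of $D$ is the largest dimension of a properly embedded simplex in a limit of $D$. It lies between $1$ and $n$. If the projective automorphisms of $D$ act cocompactly, then all limits are projectively equivalent to $D$ \cite{benz}, and the rank is the projective simplex rank of Islam and Rago \cite{ir}.

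In Section \ref{sec-norms} we show that the rank decides which norms occur in $D$.

\begin{theorem}\label{theo-norms}
Let $D$ have rank $k$, let $V$ be a normed space and let $L\ge1$. The following are equivalent.
\begin{description}
\item[(i)] For some $A$, every ball of $V$ has an $(L,A)$-embedding into $(D,h_D)$.
\item[(ii)] There is a linear map $T:V\to V_k$ with $L^{-1}\|v\|\le\|Tv\|\le L\|v\|$ for all $v\in V$.
\end{description}
\end{theorem}

Hence the rank is a quasi-isometry invariant, and no quasi-flat has dimension greater than $k$. The case $L=1$ shows that a normed space which embeds isometrically into a Hilbert geometry has a polytope as its unit ball. In particular no Hilbert geometry contains a Euclidean plane. Bletz-Siebert and Foertsch \cite{bf} proved this for $n=3$ and for domains with $C^1$ boundary.

To describe the quasi-flats of dimension $k$ we use the faces of $\overline D$, that is, its nonempty convex extreme subsets. A chain $F_1\subsetneq\dots\subsetneq F_m$ of proper faces always has length $m\le k$ (Lemma \ref{lemma-rank}). We call it a \emph{flag} if $m=k$. Choose a point $p\in D$ and a point $b_F$ in the relative interior of each proper face $F$. The \emph{sector} of a flag is
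$$
D\cap\conv\{p,b_{F_1},\dots,b_{F_k}\}.
$$
Other choices of the points change a sector by a finite Hausdorff distance only.

Let $\Sigma$ be a finite set of flags, and let $D_\Sigma$ be the union of their sectors. We view $\Sigma$ as a $(k-1)$-dimensional simplicial complex whose vertices are faces. Its cone is the set of nonnegative functions on the vertices which are supported on a flag of $\Sigma$, with the Euclidean metric. We call $\Sigma$ a \emph{sphere of flags} if this cone is bi-Lipschitz homeomorphic to $\R^k$. Every piecewise linear sphere has this property.

Our main result, proved in Sections \ref{sec-hull}--\ref{sec-proof}, is the following.

\begin{theorem}\label{theo-main}
Let $D\subset\R^n$ have rank $k$, and let $Q$ be the image of an $(L,A)$-embedding of a $k$-dimensional normed space into $(D,h_D)$.
\begin{description}
\item[(i)] There is a set $\Xi$ of at most $N$ extreme points of $\overline D$ such that each point of $Q$ lies within distance $R$ of the convex hull of at most $k+1$ points of $\Xi$. Here $N$ depends only on $n$ and $L$, and $R$ only on $D$, $L$ and $A$.
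\item[(ii)] There is exactly one sphere of flags $\Sigma$ such that $Q$ has finite Hausdorff distance from $D_\Sigma$. Conversely, every sphere of flags arises in this way from some $k$-dimensional quasi-flat.
\item[(iii)] The number of flags in $\Sigma$ satisfies $(k+1)!\le\#\Sigma\le L^{2k}(k+1)!$.
\end{description}
\end{theorem}

Thus a quasi-isometry between two Hilbert geometries induces a bijection between their spheres of flags. For small distortion only one shape is possible.

\begin{theorem}\label{theo-rigid}
If $L^{2k}<\frac{k+2}{k+1}$ in Theorem \ref{theo-main}, then $Q$ has finite Hausdorff distance from the relative interior of a properly embedded $k$-simplex.
\end{theorem}

Theorem \ref{theo-known} is the case in which the quasi-flat fills all of $D$. Another consequence is that the following equivalence, which Benoist \cite{ben2} proved for divisible domains, needs no projective symmetry.

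\begin{corollary}\label{cor-group}
Suppose that $(D,h_D)$ is quasi-isometric to a finitely generated group, or more generally to a proper metric space with cocompact isometry group. Then the rank of $D$ is the largest length of a chain of proper faces. Moreover, $D$ is strictly convex if and only if $\partial D$ is $C^1$, if and only if $(D,h_D)$ is Gromov hyperbolic.
\end{corollary}

For the domain of positive definite matrices of size $k+1$ and trace one, the simplices which meet $D$ and are spanned by $k+1$ extreme points are the maximal flats of $SL_{k+1}(\R)/SO(k+1)$. For this space Theorem \ref{theo-main}(i) is the quasi-flat theorem of Kleiner and Leeb \cite{kle} and of Eskin and Farb \cite{ef}. Quasi-flat theorems are also known for CAT(0) $2$-complexes \cite{bks}, CAT(0) cube complexes \cite{hu}, hierarchically hyperbolic spaces \cite{bhs} and coarse median spaces \cite{bow}. Hilbert geometries need not be coarse median \cite{hae}, so these results do not cover them. For spaces with a convex bicombing, Kleiner and Lang \cite{kla} show that quasi-flats of top dimension are sublinearly close to cones. Theorem \ref{theo-main} has a bounded error and a finite combinatorial answer.

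Several ideas in the proofs come from earlier work. The independence condition of Section \ref{sec-convex} is a coarse form of the tropical rank \cite{dss}, and is related to the higher rank hyperbolicity of \cite{jl}. Lemma \ref{lemma-cover}(a) is a version for general domains of the slim simplex theorem of \cite{ir}. The differentiation in Section \ref{sec-norms} is in the spirit of \cite{kir}. Trapping a quasi-flat in the hull of finitely many points is also the strategy of \cite{bhs}, and supports of top-dimensional cycles are used as in \cite{kle} and \cite{bks}.

\section{Some convex geometry}\label{sec-convex}

We place $D$ in an affine hyperplane $\{\ell=1\}$ of $\R^{n+1}$. Let $C$ be the closed cone over $\overline D$, and let $C^*$ be the cone of linear functionals which are nonnegative on $C$. We write $x\le y$ if $y-x\in C$, or equivalently if $f(x)\le f(y)$ for all $f\in C^*$. For $x\in C$ and $y\in\inte C$ put
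$$
M(x/y)=\min\{t\ge 0: x\le ty\}=\max_{f\in C^*\setminus\{0\}}\frac{f(x)}{f(y)} .
$$
Then $h=h_D$ is given by Birkhoff's formula (see \cite{nuss})
\begin{equation}\label{eqn-birkhoff}
h(x,y)=\log M(x/y)+\log M(y/x).
\end{equation}
The right hand side does not change when $x$ or $y$ is rescaled, so we let each vector of $\inte C$ stand for its multiple in $D$. If $ax\le y\le bx$, then $h(x,y)\le\log(b/a)$. Since $\ell\in C^*$, both terms in (\ref{eqn-birkhoff}) are nonnegative on $D$, and therefore
\begin{equation}\label{eqn-order}
x\le e^{h(x,y)}y\qquad\text{for } x,y\in D .
\end{equation}
Closed balls of $(D,h)$ are compact and convex.

We identify the faces of $\overline D$ with the nonzero faces of $C$. The smallest face containing $x\in C\setminus\{0\}$ is
$$
F(x)=\{y\in C: y\le tx \text{ for some } t>0\},
$$
and $F=F(b)$ exactly when $b$ is in the relative interior of $F$. The smallest face containing $F(x)$ and $F(y)$ is their \emph{join} $F(x)\vee F(y)=F(x+y)$. A face is \emph{exposed} if it equals $C\cap\ker f$ for some $f\in C^*$. Every maximal proper face is exposed.

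Call $x_0,\dots,x_m\in C$ \emph{$\varepsilon$-independent} if
$$
\varepsilon x_i\not\le\sum_{j\ne i}x_j\qquad\text{for every } i .
$$
Equivalently, there are $f_0,\dots,f_m\in C^*$ with
\begin{equation}\label{eqn-indep}
f_i(x_i)=1,\qquad \sum_{j\ne i}f_i(x_j)<\varepsilon .
\end{equation}
This property passes to subfamilies and survives small perturbations of the vectors and of the cone. In particular the vectors can always be moved into $\inte C$.

\begin{lemma}\label{lemma-rank}
For $m\ge1$ the following are equivalent.
\begin{description}
\item[(a)] The rank of $D$ is at least $m$.
\item[(b)] Some limit of $D$ has a chain of $m$ proper faces.
\item[(c)] For every $\varepsilon>0$ the cone $C$ contains $m+1$ vectors which are $\varepsilon$-independent.
\end{description}
\end{lemma}

\begin{proof}
(a)$\Rightarrow$(b). Let $\xi_0,\dots,\xi_q$, $q\ge m$, be the vertices of a properly embedded simplex in a limit with cone $C'$. The linear span of the $\xi_i$ meets $C'$ exactly in the cone which they generate. Hence $\xi_{i+1}\notin F(\xi_0+\dots+\xi_i)$, and these faces, for $0\le i<m$, form the required chain.

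(b)$\Rightarrow$(c). Let $F_0\subsetneq\dots\subsetneq F_{m-1}\subsetneq F_m=C'$ be faces of the limit cone, and put $F_{-1}=\{0\}$. We choose $x_i\in F_i\setminus F_{i-1}$ and $f_i\in C'^*$ recursively, keeping the strict inequalities $\varepsilon f_l(x_l)>\sum_{j\ne l}f_l(x_j)$ among the vectors chosen so far. Take $x_i$ so small that the inequalities for $l<i$ persist. Since $x_0+\dots+x_{i-1}\in F_{i-1}$ and $x_i\notin F_{i-1}$, we have $\varepsilon x_i\not\le x_0+\dots+x_{i-1}$, and this provides $f_i$. So $C'$ contains $m+1$ vectors which are $\varepsilon$-independent. By perturbation the same holds for a linear image of $C$, and hence for $C$.

(c)$\Rightarrow$(a). Let $x_i\in\inte C$ and $f_i$ satisfy (\ref{eqn-indep}). Benz\'ecri's theorem \cite{benz} gives a linear isomorphism $g$ which takes $\sum x_i$ to a fixed point $o\in\{\ell=1\}$, and takes $C$ to the cone over a convex body lying between two fixed balls about $o$. The vectors $gx_i$ are then bounded. So are the functionals $f_i\circ g^{-1}$, whose values at $o$ are at most $1+\varepsilon$. Letting $\varepsilon\to0$ along a subsequence, we obtain a limit cone $C'$, vectors $x_i'\in C'$ with sum $o\in\inte C'$, and $f_i'\in C'^*$ with $f_i'(x_j')=\delta_{ij}$. The $x_i'$ span a properly embedded $m$-simplex.
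\end{proof}

From now on $k$ is the rank of $D$. We fix $\varepsilon_0>0$ such that no $k+2$ vectors of $C$ are $\varepsilon_0$-independent. The next lemma says that convex hulls are coarsely $k$-dimensional.

\begin{lemma}\label{lemma-cover}
There is a constant $\delta=\delta(D)$ with the following properties.
\begin{description}
\item[(a)] If $S\subset\overline D$, then every point of $D\cap\conv S$ is within distance $\delta$ of the convex hull of at most $k+1$ points of $S$.
\item[(b)] If $S\subset D$ has at most $m$ points and diameter at most $s$, then $\conv S$ can be covered by $(k+1)m^{k+1}(s+2)^k$ balls of radius $2\delta$.
\end{description}
\end{lemma}

\begin{proof}
Take $\delta=n\log(1+1/\varepsilon_0)+\log(e+k)$.

(a) By Carath\'eodory's theorem, $x\in D\cap\conv S$ is a sum of at most $n+1$ positive multiples $x_i$ of points of $S$. If there are more than $k+1$ terms, then $\varepsilon_0x_i\le x':=x-x_i$ for some $i$. Thus $x'\le x\le(1+1/\varepsilon_0)x'$. We replace $x$ by $x'$ and repeat this at most $n$ times.

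(b) By (a) it suffices to cover the convex hull of $x_0,\dots,x_k\in S$ by $(k+1)(s+2)^k$ balls of radius $\delta$. Write a point of it as $x=\sum a_jx_j$ with $\max a_j=1$, say $a_0=1$. Let $a_j'$ be the smallest number $e^{-i}\ge a_j$ with $i\in\{0,1,\dots,\lceil s\rceil\}$. Then $a_j\le a_j'\le ea_j+e^{-s}$, and $e^{-s}x_j\le x_0\le x$ by (\ref{eqn-order}). So $x'=\sum a_j'x_j$ satisfies $x\le x'\le(e+k)x$. There are at most $(k+1)(s+2)^k$ possibilities for $x'$.
\end{proof}

\section{The proof of Theorem \ref{theo-norms}}\label{sec-norms}

\begin{proof}
(ii)$\Rightarrow$(i). Given $\rho>0$, choose $x_0,\dots,x_k\in\inte C$ and $f_0,\dots,f_k$ satisfying (\ref{eqn-indep}) with $\varepsilon=e^{-\rho}$. Define $\sigma:V_k\to D$ by $\sigma(t)=\sum e^{t_i}x_i$. By (\ref{eqn-birkhoff}) this map is $1$-Lipschitz. For $\|t\|\le\rho$ we have $e^{t_i}\le f_i(\sigma(t))\le2e^{t_i}$. Hence
$$
h(\sigma(t),\sigma(t'))\ge\|t-t'\|-2\log2
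$$
on the ball of radius $\rho$. So $\sigma\circ T$ is an $(L,2)$-embedding of the ball of radius $\rho/L$ in $V$.

(i)$\Rightarrow$(ii). Let $\varphi_j$ be an $(L,A)$-embedding of the ball of radius $j$ about $0$, and let $\omega$ be a nonprincipal ultrafilter on $\mathbb N$. For $z,w$ in the open unit ball of $V$ put
$$
x_j(z)=\varphi_j(jz)\in D,\qquad d(z,w)=\lim_\omega\frac1j\,h(x_j(z),x_j(w)).
$$
Then $L^{-1}\|z-w\|\le d(z,w)\le L\|z-w\|$. Each sequence $(f_j)$ in $C^*\setminus\{0\}$ defines a function
$$
g(z)=\lim_\omega\frac1j\log\frac{f_j(x_j(z))}{f_j(x_j(0))},
$$
which is $L$-Lipschitz by (\ref{eqn-order}). By (\ref{eqn-birkhoff}), $d(z,w)$ is the maximum of $(g-g')(z)-(g-g')(w)$ over all pairs $g,g'$ of such functions. Choose a countable family $\mathcal G$ of them which realizes this maximum for a dense set of pairs $(z,w)$. The supremum over $\mathcal G$ then equals $d(z,w)$ for all $z,w$.

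At almost every $z$ all functions of $\mathcal G$ are differentiable. At such a point let $K_z\subset V^*$ be the closed convex hull of the differentials $dg_z$, $g\in\mathcal G$, and let
$$
N_z(v)=\max_{\lambda\in K_z}\lambda(v)-\min_{\lambda\in K_z}\lambda(v).
$$
Clearly $N_z(v)\le L\|v\|$. For fixed $v$, integration along almost every line parallel to $v$ gives
$$
L^{-1}t\|v\|\le d(z,z+tv)\le\int_0^tN_{z+\tau v}(v)\,d\tau .
$$
Hence $N_z(v)\ge L^{-1}\|v\|$ for almost every $z$. Using a countable dense set of vectors $v$, we find a point $z$ at which this holds for all $v$.

We claim that $K_z$ has at most $k+1$ extreme points. Suppose that it has $k+2$. Each of them is strictly separated from the other $k+1$ by a vector of $V$, and each is a limit of differentials $dg_z$. So there are $g_0,\dots,g_{k+1}\in\mathcal G$ and $v_0,\dots,v_{k+1}\in V$ with $(dg_i)_z(v_i)>(dg_l)_z(v_i)$ for $l\ne i$. For a small $t>0$ and some $\eta>0$, the points $z_i=z+tv_i$ satisfy
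$$
g_i(z_i)-g_i(z)>g_l(z_i)-g_l(z)+\eta\qquad(l\ne i).
$$
Let $f^i$ be the $j$-th term of the sequence defining $g_i$, scaled so that $f^i(x_j(z))=1$. Let $y_i$ be the multiple of $x_j(z_i)$ with $f^i(y_i)=1$. For $\omega$-almost all $j$ we obtain $f^l(y_i)<e^{-\eta j}$ whenever $l\ne i$. For large such $j$ the vectors $y_0,\dots,y_{k+1}$ are $\varepsilon_0$-independent, which is impossible.

Therefore $K_z=\conv\{\lambda_0,\dots,\lambda_k\}$, where repetitions are allowed. The map $Tv=(\lambda_0(v),\dots,\lambda_k(v))$ satisfies $\|Tv\|=N_z(v)$.
\end{proof}

\section{The proof of Theorem \ref{theo-main}(i)}\label{sec-hull}

In this section the normed space is $\R^k$ with the maximum norm $|\cdot|$. This costs at most a factor $k$ in $L$. We assume $A\ge1$ and write $I_r=[-r,r]^k$.

Let $\varphi$ be an $(L,A)$-embedding of a subset of $\R^k$ into a metric space. The formula
\begin{equation}\label{eqn-inverse}
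\psi_i(x)=\inf_z\big(z_i+L\,d(x,\varphi(z))\big),\qquad i=1,\dots,k,
\end{equation}
defines an $L$-Lipschitz map $\psi$ from that space to $\R^k$ with $|\psi(\varphi(z))-z|\le LA$ for all $z$.

We also use Browder's continuation theorem \cite{bro}: if $I$ is a cube and $\Phi:I\times[0,1]\to I$ is continuous, then $\{(z,t):\Phi(z,t)=z\}$ has a connected subset which meets both $I\times\{0\}$ and $I\times\{1\}$.

The main step is that a quasi-flat which runs near a convex set must in fact run twice as near.

\begin{lemma}\label{lemma-halve}
Let $q=\lceil5L^2\rceil+1$. There is $s_0=s_0(D,L,A)\ge2A$ with the following property. Let $s\ge s_0$, let $P\subset D$ be convex, and let $\varphi:I_{qs}\to D$ be an $(L,A)$-embedding with $\dist(\varphi(z),P)\le s$ for all $z$. Then $\dist(\varphi(0),P)\le s/2$.
\end{lemma}

\begin{proof}
The letter $c$ denotes constants which depend only on $D$, $L$ and $A$. Let $I=I_{qs}$, and let $s_j=2^{-j}s$ for $0\le j\le J$, where $1\le s_J<2$. Divide $I$ into cubes of side $s_j$. Let $\varphi_j:I\to D$ be the continuous map which agrees with $\varphi$ at the vertices of these cubes and is affine in each variable on each cube. For each vertex $v$ of the coarsest grid choose a point of $P$ within distance $2s$ of $\varphi(v)$. Interpolating these points in the same way gives a map $\varphi_{-1}:I\to P$.

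Let $H:I\times[0,1]\to D$ be the concatenation of the affine homotopies
$$
\varphi_J\to\varphi_{J-1}\to\dots\to\varphi_0\to\varphi_{-1}.
$$
Each $H(z,t)$ is a convex combination of points within distance $Ls+A+2s\le4Ls$ of $\varphi(z)$. Since balls are convex, $h(H(z,t),\varphi(z))\le4Ls$. With $\psi$ as in (\ref{eqn-inverse}) this gives
\begin{equation}\label{eqn-near}
|\psi(H(z,t))-z|\le4L^2s+LA\le5L^2s .
\end{equation}

We first show that the image of $H$ is small. Over a cube of side $s_j$, the homotopy from $\varphi_{j+1}$ to $\varphi_j$ stays in the convex hull of a set of at most $3^k$ points with diameter at most $(L+A)s_j$. By Lemma \ref{lemma-cover}(b) this hull is covered by $cs_j^k$ balls of radius $2\delta$. There are $(2qs/s_j)^k$ such cubes, so $cs^k$ balls suffice for each $j$. The same bound holds for the last homotopy, where each cube contributes at most $2^{k+1}$ points with diameter at most $cs$. Altogether, the image of $H$ is covered by $cs^k\log s$ balls of radius $2\delta$.

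Now suppose that $\dist(\varphi(0),P)>s/2$, and let $|w|\le s/(8L)$. By (\ref{eqn-near}) the map $(z,t)\mapsto z+w-\psi(H(z,t))$ takes values in $I$. Browder's theorem gives a connected set $Z_w\subset I\times[0,1]$ on which $\psi\circ H=w$, and which meets both ends.

At a point $(z,1)\in Z_w$ we have $H(z,1)\in P$. At a point $(z,0)\in Z_w$ we have $h(H(z,0),\varphi(z))\le2L+A$. Hence $|z-w|\le c$, and for large $s$
$$
h(H(z,0),\varphi(0))\le s/8+c\le s/4 .
$$
Thus $\dist(H(z,0),P)>s/4$, and $\dist(H(\cdot),P)$ takes every value of $[0,s/4]$ on $Z_w$.

It follows that the $L$-Lipschitz map $x\mapsto(\psi(x),\dist(x,P))$ sends the image of $H$ onto a set containing $I_{s/(8L)}\times[0,s/4]$. Comparing volumes in $\R^{k+1}$ gives $s^{k+1}\le cs^k\log s$. This is false once $s$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-main}(i)]
Let $\varphi:\R^k\to D$ be an $(L,A)$-embedding and let $s\ge s_0$. The cube $I_{3qs}$ has an $s/(2L)$-net with $N_1$ points, where $N_1$ depends only on $k$ and $L$. Let $S_s$ be the image of this net and let $P_s=\conv S_s$. Then $\varphi(I_{3qs})$ lies within distance $s$ of $P_s$.

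We apply Lemma \ref{lemma-halve} to translated cubes at the scales $s,s/2,s/4,\dots$ in turn. After $i$ steps,
$$
\dist(\varphi(z),P_s)\le2^{-i}s\qquad\text{for } |z|\le(1+2^{1-i})qs .
$$
We may continue until $2^{-i}s<s_0$. So $\varphi(I_{qs})$ lies within distance $s_0$ of $P_s$.

Let $s\to\infty$ along a sequence for which the $N_1$ points of $S_s$ converge in $\overline D$, and let $S$ be the set of their limits. Since closed balls are compact, every $\varphi(z)$ lies within distance $s_0$ of $D\cap\conv S$. Each point of $S$ is a convex combination of at most $n+1$ extreme points. Let $\Xi$ consist of all these extreme points. By Lemma \ref{lemma-cover}(a) the statement holds with $N=(n+1)N_1$ and $R=s_0+\delta$.
\end{proof}

\section{Some asymptotic geometry}\label{sec-asympt}

We now build a polyhedral model for the convex hull of finitely many boundary points. From here on, constants and bounds may depend on all the data which have been fixed.

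Let $\cL$ be a finite set of faces which contains $C$ and is closed under joins. Put $b_C=p$. Let $W$ be the space of real functions on $\cL$ which vanish at $C$, with the norm $\|u\|=\max u-\min u$. The map
$$
\beta:W\to D,\qquad\beta(u)=\sum_{F\in\cL}e^{u(F)}b_F ,
$$
is $1$-Lipschitz by (\ref{eqn-birkhoff}).

For a proper face $G\in\cL$, let $1_G(F)$ be $1$ if $F\subset G$ and $0$ otherwise. The matrix of these values is unitriangular, so the functions $1_G$ form a basis of $W$. For a chain $\tau$ of proper faces in $\cL$, let $Y_\tau$ be the orthant spanned by the $1_G$ with $G\in\tau$. Let $Y$ be the union of all these orthants. By Lemma \ref{lemma-rank} it has dimension at most $k$, and its $k$-dimensional orthants are those of the flags.

For a set $\Sigma$ of flags in $\cL$ put $Y_\Sigma=\bigcup_{\tau\in\Sigma}Y_\tau$. This is a linear copy of the cone over $\Sigma$. We will use the following condition on a set $\Sigma$ of chains of equal length:
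\begin{description}
\item[$(*)$] for each chain in $\Sigma$ and each position $i$, there is another chain in $\Sigma$ which differs from it in the $i$-th member only.
\end{description}
A sphere of flags satisfies $(*)$, because its cone is a manifold without boundary.

\begin{lemma}\label{lemma-sector}
\begin{description}
\item[(a)] For a flag $\tau$ in $\cL$, the orthant $Y_\tau$ is isometric to the chamber $\{t_1\ge\dots\ge t_{k+1}\}$ of $V_k$, and $\beta(Y_\tau)$ has finite Hausdorff distance from the sector of $\tau$.
\item[(b)] If a set $\Sigma$ of flags in $\cL$ satisfies $(*)$, then $h(\beta(u),\beta(u'))-\|u-u'\|$ is bounded on $Y_\Sigma\times Y_\Sigma$.
\end{description}
\end{lemma}

\begin{proof}
(a) Let $\tau=(F_1,\dots,F_k)$ and $F_{k+1}=C$. For $F\in\cL$ let $i(F)$ be the least $i$ with $F\subset F_i$. The elements of $Y_\tau$ are the functions $u(F)=t_{i(F)}$ with $t_1\ge\dots\ge t_{k+1}=0$. This gives the isometry.

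Since $b_F$ is at most a constant times $b_{F_{i(F)}}$, the point $\beta(u)$ has bounded distance from $\sum_ie^{t_i}b_{F_i}$, which lies in the sector. Conversely, a point of the sector has the form $\sum_{i\le k+1}a_ib_{F_i}$ with $a_i\ge0$ and $a_{k+1}>0$. Replacing each $a_i$ by $\max_{l\ge i}a_l$ moves it by a bounded amount and makes the coefficients nonincreasing.

(b) We first show, by downward induction on $i$, that the $i$-th member of every flag in $\Sigma$ is exposed. No chain of proper faces is longer than $k$, so $F_k$ is a maximal proper face and hence exposed. For $i<k$, let $F'_{i+1}$ be a replacement for $F_{i+1}$ given by $(*)$. Then $F_{i+1}\cap F'_{i+1}=F_i$, since otherwise there would be a longer chain. An intersection of two exposed faces is exposed, which completes the induction.

Now let $u,u'\in Y_\Sigma$, with $u'\in Y_\tau$ and $\tau=(F_1,\dots,F_k)\in\Sigma$. Given $F\in\cL$, put $i=i(F)$ and choose $f\in C^*$ exposing $F_{i-1}$. If $i=1$, take $f=\ell$. Then $f(b_F)>0$, and $u'(G)\le u'(F)$ for every $G\in\cL$ with $f(b_G)>0$. Therefore
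$$
\frac{f(\beta(u))}{f(\beta(u'))}\ge\frac{f(b_F)}{\sum_Gf(b_G)}\,e^{u(F)-u'(F)} .
$$
Only finitely many functionals $f$ are needed, so
$$
\log M(\beta(u)/\beta(u'))\ge\max(u-u')-c
$$
for a constant $c$. Adding the same inequality with $u$ and $u'$ exchanged proves (b), as $\beta$ is $1$-Lipschitz.
\end{proof}

\begin{lemma}\label{lemma-alpha}
Let $\Xi$ be a finite set of extreme points whose convex hull meets $D$, and let $\cL$ consist of the joins of the nonempty subsets of $\Xi$. Then there is a Lipschitz map $\alpha:D\to Y$ such that $h(\beta(\alpha(x)),x)$ is bounded on $D\cap\conv\Xi$.
\end{lemma}

\begin{proof}
Define a Lipschitz map $D\to W$, $x\mapsto a_x$, by
$$
a_x(F)=\log M(p/x)-\log M(b_F/x).
$$
Then $\beta(a_x)$ is a multiple of $x^*=\sum_Fb_F/M(b_F/x)$, and $x^*\le(\#\cL)\,x$. If $x=\sum_{\xi\in\Xi}c_\xi\xi$ with $c_\xi\ge0$, then $c_\xi\le1/M(\xi/x)$, and so $x\le x^*$. Thus $h(\beta(a_x),x)\le\log\#\cL$ on $D\cap\conv\Xi$.

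Next we show that $a_x$ has bounded distance from $Y$. If $G$ is the join of distinct faces $F_1,\dots,F_m\in\cL$, then $b_G$ and $\sum b_{F_i}$ are each at most a constant times the other. Since $M(\cdot/x)$ is monotone, homogeneous and subadditive, there is a constant $\kappa$, independent of $x$, such that
\begin{equation}\label{eqn-join}
\big|a_x(F_1\vee\dots\vee F_m)-\min_ia_x(F_i)\big|\le\kappa .
\end{equation}
In particular $a_x\ge-\kappa$, because $F\vee C=C$.

For $\kappa<t\le\max a_x$ let $G_t$ be the join of all $F\in\cL$ with $a_x(F)\ge t$. By (\ref{eqn-join}) we have $a_x(G_t)\ge t-\kappa>0$, so $G_t$ is a proper face. The faces $G_t$ form a chain. Hence $u=\int1_{G_t}\,dt$, taken over this possibly empty range of $t$, belongs to $Y$. The inclusion $F\subset G_t$ holds if $t\le a_x(F)$, and by (\ref{eqn-join}) it fails if $t>a_x(F)+2\kappa$. Therefore $|u(F)-a_x(F)|\le\kappa$ for all $F$.

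Finally, there is a Lipschitz retraction $r:W\to Y$. In the coordinates $y_G$ of the basis $(1_G)$ it is given by
$$
r(y)_G=\max\{0,\;y_G-m_G\},
$$
where $m_G$ is the maximum of $0$ and of all $y_{G'}$ with $G'$ incomparable to $G$. The map $\alpha(x)=r(a_x)$ is Lipschitz and has bounded distance from $a_x$, so it has the required property.
\end{proof}

The last lemma of this section is combinatorial. We call the largest member of a chain its \emph{top}.

\begin{lemma}\label{lemma-count}
Let $G$ be a face, and let $j\ge1$ be the largest length of a chain of faces properly contained in $G$. Let $\Sigma$ be a nonempty finite set of such chains of length $j$ which satisfies $(*)$. Then one of the following holds.
\begin{description}
\item[(a)] $\Sigma$ has at least $j+2$ different tops, and $\#\Sigma\ge(j+2)\,j!$.
\item[(b)] $\Sigma$ has exactly $j+1$ tops. There are extreme points $\xi_0,\dots,\xi_j$ with $F(\xi_0+\dots+\xi_j)=G$ such that $\Sigma$ consists of the $(j+1)!$ chains
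$$
F(\xi_{\pi(0)})\subset F(\xi_{\pi(0)}+\xi_{\pi(1)})\subset\dots\subset F(\xi_{\pi(0)}+\dots+\xi_{\pi(j-1)}),
$$
where $\pi$ runs through the permutations of $\{0,\dots,j\}$.
\end{description}
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=1$ the set $\Sigma$ consists of at least two extreme points, and any two of them have join $G$.

Let $j\ge2$. For a top $F$, delete $F$ from the chains which end in it. The resulting set $\Sigma_F$ satisfies the hypothesis for $F$ and $j-1$. So it has at least $j$ tops and at least $j!$ elements. By $(*)$, each top $H$ of $\Sigma_F$ lies in a top $F'\ne F$ of $\Sigma$. For any such $F'$ we have $F\cap F'=H$, by the maximality of $j$. Different $H$ thus lead to different $F'$, and $\Sigma$ has at least $j+1$ tops. If it has more, then (a) holds.

Suppose that there are exactly $j+1$ tops. Then each $\Sigma_F$ has exactly $j$ tops, so it is as in (b) with a set $X_F$ of $j$ extreme points. Moreover, for each top $F'\ne F$ the face $H=F\cap F'$ is a top of $\Sigma_F$, and $F'$ is the only other top of $\Sigma$ which contains $H$. By $(*)$, every chain of $\Sigma$ which ends in $H\subset F$ remains in $\Sigma$ when $F$ is replaced by $F'$. The first members of these chains are all but one of the points of $X_F$. Hence $X_F$ and $X_{F'}$ have $j-1$ points in common. They are not equal, since their joins differ. The point of $X_F$ missing from $X_{F'}$ determines $H$, and so it determines $F'$.

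Fix $F$ and write $X_F=\{\xi_1,\dots,\xi_j\}$. The other sets $X_{F'}$ have the form $(X_F\setminus\{\xi_l\})\cup\{\eta_l\}$ with $\eta_l\notin X_F$, one for each $l=1,\dots,j$. Any two of them share $j-1$ points, so all $\eta_l$ are equal to one point $\xi_0$. The face $F(\xi_0+\dots+\xi_j)$ contains two different tops, so it equals $G$. This proves (b).
\end{proof}

\section{The proof of Theorems \ref{theo-main} and \ref{theo-rigid}}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{theo-main}(ii) and (iii)]
Let $\varphi:V\to D$ be an $(L,A)$-embedding with image $Q$, where $\dim V=k$. Take $\Xi$ from part (i), and take $\cL$ and $\alpha$ from Lemma \ref{lemma-alpha}. Interpolation on a unit grid gives a continuous map $\varphi'$ at bounded distance from $\varphi$. Put $\gamma=\alpha\circ\varphi':V\to Y$.

Since $Q$ lies in a bounded neighborhood of $D\cap\conv\Xi$, the map $\beta\circ\gamma$ has bounded distance from $\varphi$. As $\alpha$ and $\beta$ are Lipschitz, $\gamma$ is a quasi-isometric embedding. In particular it is proper.

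\emph{Existence of $\Sigma$.} Triangulate $Y$ by subdividing its unit cubes, so that every orthant is a subcomplex. By simplicial approximation we may move $\gamma$ by a bounded amount and assume that it is simplicial for a locally finite triangulation of $V$. Then $\gamma(V)$ is a subcomplex of $Y$. The fundamental cycle of $V$ with coefficients in $\mathbb Z/2$ is mapped to a locally finite $k$-cycle $\zeta$ in $\gamma(V)$.

A $(k-1)$-simplex which meets the interior of a $k$-dimensional orthant lies in exactly two $k$-simplices of $Y$. So the coefficient of $\zeta$ is constant on each such orthant. Hence $\zeta$ is the sum of the orthants of a set $\Sigma$ of flags, and $Y_\Sigma\subset\gamma(V)$. Since $\partial\zeta=0$, the set $\Sigma$ satisfies $(*)$.

By (\ref{eqn-inverse}) there is a Lipschitz map $\psi:Y\to V$ such that $\psi\circ\gamma$ has bounded distance from the identity. Then $\psi$ is proper on $\gamma(V)$, and $\psi\circ\gamma$ is properly homotopic to the identity. So $\psi_*\zeta$ represents the fundamental class of $V$ in locally finite homology. This class has nonzero image in $H_k(V,V\setminus\{w\};\mathbb Z/2)$ for every $w\in V$. It follows that $\psi(Y_\Sigma)=V$, and in particular $\Sigma\ne\emptyset$.

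Given $w\in V$, choose $u\in Y_\Sigma$ with $\psi(u)=w$, and write $u=\gamma(z)$. Then $\|z-w\|$ is bounded independently of $w$, and hence so is $\|\gamma(w)-u\|$. Thus $\gamma(V)$ has finite Hausdorff distance from $Y_\Sigma$. Applying $\beta$ and Lemma \ref{lemma-sector}(a), we see that $Q$ has finite Hausdorff distance from $D_\Sigma$.

\emph{$\Sigma$ is a sphere of flags.} By Lemma \ref{lemma-sector}(b), the difference
$$
\|\gamma(z)-\gamma(w)\|-h(\varphi(z),\varphi(w))
$$
is bounded. So $\gamma$ is an $(L,A')$-embedding, with the original constant $L$ and some $A'$. Along a sequence $t\to\infty$ the maps $z\mapsto\gamma(tz)/t$ converge locally uniformly to an $L$-bi-Lipschitz embedding $\gamma_\infty$ with $\gamma_\infty(0)=0$. Its image is $Y_\Sigma$, because $Y_\Sigma$ is a closed cone at finite Hausdorff distance from $\gamma(V)$. Hence $\Sigma$ is a sphere of flags.

\emph{The number of flags.} The $k$-dimensional Hausdorff measure of the unit ball has the same value $\omega_k$ in all $k$-dimensional normed spaces (see \cite{kir}). The space $V_k$ is tiled by $(k+1)!$ congruent chambers. By Lemma \ref{lemma-sector}(a), the unit ball about $0$ in $Y_\Sigma$ therefore has measure $\#\Sigma\cdot\omega_k/(k+1)!$. This ball is contained in the image under $\gamma_\infty$ of a ball of radius $L$, so its measure is at most $L^{2k}\omega_k$. This is the upper bound in (iii). The lower bound follows from Lemma \ref{lemma-count} with $G=C$ and $j=k$.

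\emph{Uniqueness and the converse.} Let $\Sigma$ and $\Sigma'$ be any two spheres of flags, and let $\cL$ now be a finite set as in Section \ref{sec-asympt} which contains all their faces. The set $\Sigma\cup\Sigma'$ satisfies $(*)$. Suppose that $D_\Sigma$ and $D_{\Sigma'}$ have finite Hausdorff distance. By Lemma \ref{lemma-sector} the same holds for the closed cones $Y_\Sigma$ and $Y_{\Sigma'}$. These cones are then equal, and so $\Sigma=\Sigma'$.

Finally, for any sphere of flags $\Sigma$, compose a bi-Lipschitz homeomorphism $\R^k\to Y_\Sigma$ with $\beta$. By Lemma \ref{lemma-sector} the image is a quasi-flat at finite Hausdorff distance from $D_\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-rigid}]
By Theorem \ref{theo-main}(iii) we have $\#\Sigma<(k+2)\,k!$. So $\Sigma$ is as in Lemma \ref{lemma-count}(b), with extreme points $\xi_0,\dots,\xi_k$ whose sum lies in $\inte C$. For each $l$ the points $\xi_i$, $i\ne l$, lie in a proper face. Hence some nonzero $f_l\in C^*$ vanishes on them, and necessarily $f_l(\xi_l)>0$. Thus the $\xi_i$ span a properly embedded $k$-simplex. Take its barycenter for $p$, and the barycenters of its faces for the points $b_F$. Then the sectors of $\Sigma$ come from its barycentric subdivision, and $D_\Sigma$ is its relative interior.
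\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-group}]
Let $X$ be the cocompact space. By Theorem \ref{theo-norms}, all balls of $V_k$ embed quasi-isometrically into $X$ with the same constants. After composing with isometries, we may assume that the origin is always sent into a fixed compact set. A diagonal argument on a lattice of $V_k$ then gives a $k$-dimensional quasi-flat in $X$, and hence one in $D$. By Theorem \ref{theo-main} there is a sphere of flags. So $\overline D$ has a chain of $k$ proper faces, and by Lemma \ref{lemma-rank} it has no longer one.

If $k\ge2$, the second member of a flag contains a segment, so $D$ is not strictly convex. Also, by $(*)$ the face $F_{k-1}$ of a flag in the sphere lies in two different maximal proper faces. Their supporting hyperplanes differ, so $\partial D$ is not $C^1$. Hence each of the two boundary conditions forces $k=1$.

If $k=1$, then all limits of $D$ are strictly convex by Lemma \ref{lemma-rank}, and Benoist \cite{ben1} showed that this implies Gromov hyperbolicity. Conversely, a Gromov hyperbolic Hilbert geometry is strictly convex with $C^1$ boundary, see \cite{ben1} and \cite{kn}.
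\end{proof}

We end by explaining how Theorem \ref{theo-known} is contained in these results. Suppose that $D$ is quasi-isometric to a normed space $V$. Theorem \ref{theo-norms} gives $\dim V\le k$. It also shows that the balls of $V_k$ embed uniformly into $V$, which gives $\dim V\ge k$ by comparing volumes. So $D$ lies in a bounded neighborhood of $D\cap\conv\Xi$, with $\Xi$ as in Theorem \ref{theo-main}(i). By (\ref{eqn-order}), a sequence at bounded distance from one converging to an extreme point converges to the same point. Hence all extreme points of $\overline D$ lie in $\conv\Xi$, and $\overline D$ is a polytope. For an isometry, Theorem \ref{theo-rigid} and the same argument show that $\overline D$ is a simplex. Conversely, a polytope has rank $n$, its flags form a piecewise linear sphere, and their sectors cover $D$.

\end{document}
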